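\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=25mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\Z{\mathbb Z}\def\R{\mathbb R}\def\Q{\mathbb Q}\def\C{\mathbb C}
\def\FF{\mathfrak F}\def\HH{\mathcal H}\def\e{\mathbf e}\def\eps{\varepsilon}
\def\alg{\mathrm{alg}}\def\hT{\mathrm{ht}}\def\rcp{\mathrm{rcp}}
\def\cov{\mathrm{covol}}\def\Tr{\mathrm{Tr}}\def\id{\mathrm{id}}\def\vN{\mathsf S}

\title{A twisted bridge theorem and the entropy of\\ noncommutative toral automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
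Let a group $G$ act on a discrete Abelian group $X$ and, compatibly, on a twisted group $C^*$-algebra of $X$ with commutator bicharacter $\omega$. We prove that the Voiculescu--Brown topological entropy of the second action equals the algebraic entropy of the first, once the cardinality of a trajectory $T$ is replaced by the operator norm of the matrix $(\omega(x,y))_{x,y\in T}$. This holds for $G=\Z^k$ and arbitrary $X$, and for every countably infinite amenable $G$ when $X$ is torsion.

As a consequence, we compute the entropy of every noncommutative toral automorphism. A hyperbolic matrix in $\mathrm{SL}_2(\Z)$ with spectral radius $\kappa$ acts on the irrational rotation algebra $A_\theta$ with entropy $(1-1/\mu(\theta))\log\kappa$, where $\mu(\theta)$ is the irrationality exponent of $\theta$. We also show that the Voiculescu--Brown entropy is not additive under tensor products, and that the Connes--Narnhofer--Thirring entropy of the trace is $\frac12\log\kappa$ for all irrational $\theta\in\Q(\kappa)$.
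\end{abstract}

\section*{Introduction}

The entropy of an action on a compact Abelian group can be computed by counting in the dual group. Let $G$ be a countably infinite amenable group with a fixed right F\o lner sequence $(F_n)$, and let $\lambda$ be an action of $G$ on a discrete Abelian group $X$. Denote by $\FF(X)$ the family of finite symmetric subsets of $X$ containing $0$. The {\em trajectories} of $E\in\FF(X)$ and the {\em algebraic entropy} of $\lambda$ are
\[
T_F(E)=\sum_{s\in F}\lambda_s(E),\qquad h_\alg(\lambda)=\sup_{E\in\FF(X)}\lim_{n}\frac{\log|T_{F_n}(E)|}{|F_n|}.
\]
The {\em Bridge Theorem} states that $h_\alg(\lambda)$ is the topological entropy of the dual action on $\widehat X$. For single maps it goes back to Weiss~\cite{We} and Peters~\cite{Pe}. Dikranjan, Giordano Bruno and Virili~\cite{DGV} proved it, together with the Addition Theorem, for all cancellative right amenable monoids.

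The algebra $C(\widehat X)$ is generated by commuting unitaries indexed by $X$. If we let them commute only up to phases, we obtain the {\em twisted group algebra} $A=C^*(X,\sigma)$ of a circle-valued $2$-cocycle $\sigma$:
\[
u_xu_y=\sigma(x,y)u_{x+y},\qquad u_xu_y=\omega(x,y)u_yu_x .
\]
Noncommutative tori and the algebras of binary shifts are of this form. An action $\alpha$ of $G$ on $A$ {\em lies over} $\lambda$ if $\alpha_s(u_x)$ is a scalar multiple of $u_{\lambda_s(x)}$ for all $s$ and $x$.

Voiculescu~\cite{Vo} extended topological entropy to an invariant $\hT$ of automorphisms of nuclear $C^*$-algebras, and Brown~\cite{Br} extended it further to exact ones. Its value on noncommutative toral automorphisms, that is, for $X=\Z^d$ and $G=\Z$, has been in question since the invariant was introduced. The known bounds are
\[
\tfrac12\,h_\alg(\lambda)\le\hT(\alpha)\le h_\alg(\lambda).
\]
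The upper one is due to Voiculescu~\cite{Vo} and the lower one to Kerr and Li~\cite{KL}. To the best of our knowledge, the exact value was not known for a hyperbolic automorphism of any irrational rotation algebra.

We show that the Bridge Theorem remains true after twisting, if the size of a finite set $T\subseteq X$ is measured by the operator norm
\[
\|T\|_\omega=\big\|(\omega(x,y))_{x,y\in T}\big\|_{\ell^2(T)\to\ell^2(T)} .
\]
Accordingly, we define the {\em twisted algebraic entropy}
\[
h_\alg(\lambda,\omega)=\sup_{E\in\FF(X)}\limsup_n\frac{\log\|T_{F_n}(E)\|_\omega}{|F_n|}.
\]
When $\omega=1$ we have $\|T\|_\omega=|T|$, and this is $h_\alg(\lambda)$.

\medskip\noindent
{\bf Twisted Bridge Theorem.} {\em Let $\alpha$ be an action of $G$ on $C^*(X,\sigma)$ lying over $\lambda$. Assume that either
\begin{enumerate}[\rm (a)]
\item $G=\Z^k$ and $F_n=\{0,\dots,n-1\}^k$, with $X$ arbitrary; or
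\item $X$ is torsion, with $G$ and $(F_n)$ arbitrary.
\end{enumerate}
Then $\hT(\alpha)=h_\alg(\lambda,\omega)$. If $h_\alg(\lambda)<\infty$ and $0<\delta<1$, the same number is obtained when $\|T\|_\omega$ is replaced by the largest cardinality of a set $\Sigma\subseteq T$ such that $|\omega(x,y)-1|\le\delta$ for all $x,y\in\Sigma$.}

\medskip
So the entropy is the growth rate of the largest almost commuting subsets of the trajectories.

For tori the theorem gives an explicit formula. Put $\e(t)=e^{2\pi it}$. Let $\Theta$ be a real skew-symmetric $d\times d$ matrix, and let $A_\Theta$ be the twisted group algebra of $\Z^d$ with $\omega(x,y)=\e(\langle\Theta x,y\rangle)$. Let $S\in\mathrm{GL}_d(\Z)$ preserve $\omega$, and let $\alpha_{S,\Theta}$ be an automorphism of $A_\Theta$ lying over $S$. Write $h(S)$ for the sum of $\log^+|z|$ over the eigenvalues $z$ of $S$. Finally, let $K_n$ be the convex hull of the vectors $\pm S^je_i$ with $0\le j<n$ and $1\le i\le d$, and let $K_n^\circ$ be its polar body.

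\medskip\noindent
{\bf Twisted Yuzvinski Formula.} {\em
\begin{enumerate}[\rm (1)]
\item With $N_n=|\{(y,k)\in\Z^d\times\Z^d: y\in K_n,\ \Theta y-k\in K_n^\circ\}|$, we have
\[
\hT(\alpha_{S,\Theta})=\frac12\,h(S)+\frac12\limsup_n\frac{\log N_n}{n}.
\]
\item Let $S\in\mathrm{SL}_2(\Z)$ have spectral radius $\kappa>1$, and let $\omega(x,y)=\e(\theta\det(x,y))$ with $\theta$ irrational. Then
\[
\hT(\alpha_{S,\theta})=\Big(1-\frac1{\mu(\theta)}\Big)\log\kappa .
\]
\end{enumerate}}

Here $\mu(\theta)\in[2,\infty]$ is the supremum of those $\mu$ for which $|\theta-p/q|<q^{-\mu}$ has infinitely many rational solutions. Hence the entropy is $\frac12\log\kappa$ for almost every $\theta$ and, by Roth's theorem, for every algebraic irrational $\theta$. Among irrational parameters, the classical value $\log\kappa$ occurs exactly at the Liouville numbers. Every intermediate value occurs as well.

We give two further applications. The first is that the Addition Theorem does not survive twisting, even for direct sums: there are $\theta_1,\theta_2$ such that
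\[
\hT(\alpha_{S,\theta_1})=\hT(\alpha_{S,\theta_2})=\log\kappa,\qquad \hT(\alpha_{S,\theta_1}\otimes\alpha_{S,\theta_2})=\tfrac32\log\kappa .
\]
For the Connes--Narnhofer--Thirring entropy $h_\tau$ of~\cite{CNT}, the tensor product formula was shown to fail in~\cite{NST}. We know of no earlier example for $\hT$.

The second application concerns $h_\tau(\alpha_{S,\theta})$, where $\tau$ is the canonical trace. These systems were studied in~\cite{BNS} as quantized cat maps. Their entropy vanishes for almost every $\theta$~\cite{NT}, and it is positive for certain irrational $\theta\in\Q(\kappa)$~\cite{Ne}. We prove that it equals $\frac12\log\kappa$ for all irrational $\theta\in\Q(\kappa)$.

\smallskip
The proof of the Twisted Bridge Theorem rests on finding, in a slightly enlarged trajectory, about $\|T\|_\omega$ elements whose unitaries have a common approximate eigenvector. We find them by means of the lattice of signature $(r,r)$ which also underlies the Morita theory of noncommutative tori~\cite{RS}, using Gaussian sums in the manner of Banaszczyk~\cite{Ba}. Absorbing a small commutator into Weyl operators is an idea of Haagerup and R\o rdam~\cite{HR}. The approximate eigenvector then yields both inequalities. For the lower bound we adapt Nayak's bound on quantum random access codes~\cite{Na}. Kerr and Li tensor with the whole conjugate algebra, whereas we tensor with one small approximate representation of it. For the upper bound we sample the dual group at random, in the spirit of~\cite{AW}.

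The untwisted Bridge Theorem is an input to the proof. The construction of the approximate eigenvector loses a factor $r^{O(r)}$ in a group of rank $r$. For this reason we do not obtain the theorem for arbitrary amenable groups when $X$ is not torsion.

\smallskip
We proceed as follows. Background material is collected in \S\ref{s:pre}, and the approximate eigenvectors are constructed in \S\ref{s:coh}. In \S\ref{s:top} we derive the two estimates on the topological side, both valid for every amenable group. The Twisted Bridge Theorem is proved in \S\ref{s:proof}, and \S\ref{s:tori} contains the results on tori.

\section{Preliminary results and definitions}\label{s:pre}

\subsection{Twisted group algebras}

We fix a normalized cocycle $\sigma$ on $X$ and put $A=C^*(X,\sigma)$. This nuclear $C^*$-algebra is universal for its defining relations, and it acts faithfully on $\ell^2(X)$ by $u_x\delta_y=\sigma(x,y)\delta_{x+y}$. The commutator $\omega$ is a bicharacter with $\omega(x,x)=1$. The canonical trace is given by $\tau(u_x)=0$ for $x\ne0$. The compact group $\widehat X$, with Haar probability measure $d\chi$, acts on $A$ by $\gamma_\chi(u_x)=\chi(x)u_x$, and $\int\gamma_\chi(a)\,d\chi=\tau(a)1$.

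We use the following standard facts.
\begin{enumerate}[(T1)]
\item For a subgroup $Y\le X$, the $u_y$ with $y\in Y$ generate a copy of $C^*(Y,\sigma)$, which is the range of a conditional expectation.
\item Cocycles with the same commutator are cohomologous~\cite{Kl}. In particular, there is an automorphism of $A$ over every automorphism of $X$ that preserves $\omega$.
\item Let $\beta$ be an alternating form on a Euclidean space $V$, viewed also as a skew-symmetric operator, and let $|\beta|=(\beta^*\beta)^{1/2}$. The Fock representation provides unitaries $w(v)$, $v\in V$, and a unit vector $\Omega$ with
\[
w(v)w(v')=\e(\beta(v,v')/2)\,w(v+v'),\qquad\langle w(v)\Omega,\Omega\rangle=\exp\big(-\tfrac\pi2\langle|\beta|v,v\rangle\big).
\]
\item Call a subgroup {\em isotropic} if a given alternating bicharacter is trivial on it. A maximal isotropic subgroup $L$ of a finite Abelian group $H$ is its own orthogonal, so $|L|^2\ge|H|$.
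\end{enumerate}

\subsection{Background on the algebraic entropy}

If $X$ is countable, then $h_\alg(\lambda)$ is the Kolmogorov--Sinai entropy of the dual action $\chi\mapsto\chi\circ\lambda_s$ with respect to $d\chi$. Indeed, it is the topological entropy of this action by the Bridge Theorem~\cite{DGV}, and Haar measure has maximal entropy~\cite{De}.

For $E\in\FF(X)$ we write $E^{(m)}$ for the $m$-fold sum $E+\dots+E$, and $E_F=\bigcup_{s\in F}\lambda_s(E)$. Note that $T_F(E)+T_F(E')=T_F(E+E')$. A probability measure $\nu$ on $X$ is {\em $(D,\delta)$-invariant} if $\|\nu(\cdot-x)-\nu\|_1\le\delta$ for all $x\in D$. The next construction is due to Peters; compare~\cite[Appendix~A]{DGV}.

\begin{lemma}\label{l:peters}
Given $E\in\FF(X)$ and $\delta>0$, there is $m\ge1$ with the following property. For each non-empty finite $F\subseteq G$ there is an $(E_F,\delta)$-invariant probability measure $\nu_F$ with support $T_F(E^{(m)})$ and with $\max\nu_F\le e^{\delta|F|}/|T_F(E)|$.
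\end{lemma}
\begin{proof}
By polynomial growth there is $m$ with $|E^{(m+1)}|\le(1+\delta/2)|E^{(m)}|$. The uniform measure on $E^{(m)}$ is then $(E,\delta)$-invariant. So the convolution $\nu_F$ of its images under the $\lambda_s$, $s\in F$, is $(E_F,\delta)$-invariant.

Let $c_m(y)$ be the number of tuples $(y_s)\in(E^{(m)})^F$ with $\sum_s\lambda_s(y_s)=y$. For $x\in T_F(E)$ we have $c_{m+1}(y+x)\ge c_m(y)$. Summing over $x$ gives $|E^{(m+1)}|^{|F|}\ge|T_F(E)|\,c_m(y)$, and the bound on $\max\nu_F$ follows.
\end{proof}

In the terminology of~\cite{DGV}, the function $\log\|\cdot\|_\omega$ is a monotone norm on the monoid $(\FF(X),+)$. It need not be subadditive, but it has the following properties.

\begin{lemma}\label{l:norm}
Let $T,T',D$ be non-empty finite subsets of $X$. Then:
\begin{enumerate}[\rm(1)]
\item $|T|^{1/2}\le\|T\|_\omega\le|T|$;
\item if $T'\subseteq T+D$, then $\|T'\|_\omega\le|D|\,\|T\|_\omega$;
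\item if $|\omega-1|\le\delta$ on $T\times T$, then $\|T\|_\omega\ge(1-\delta)|T|$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) holds because all entries have modulus $1$. For (3), test the matrix on a constant vector. For (2), split $T'$ into at most $|D|$ parts, each contained in a translate of $T$. Up to multiplication by diagonal unitaries, each of the resulting blocks is a submatrix of the matrix of $T$.
\end{proof}

\subsection{Background on the topological entropy}

The {\em rank} of $\bigoplus_iM_{n_i}(\C)$ is $\sum_in_i$. For a finite set $D\subseteq X$, let $\rcp(D,\delta)$ be the least rank of a finite-dimensional $C^*$-algebra $B$ admitting unital completely positive (ucp) maps $\Phi\colon A\to B$ and $\Psi\colon B\to A$ with $\|\Psi\Phi(u_x)-u_x\|\le\delta$ for all $x\in D$. Using a conditional expectation, one may replace $B$ by the full matrix algebra of the same rank. The $u_x$ span a dense subspace of $A$ and ucp maps are contractive, so Voiculescu's definition, taken along $(F_n)$, reads
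\[
\hT(\alpha)=\sup_{E\in\FF(X),\ \delta>0}\ \limsup_n\frac{\log\rcp(E_{F_n},\delta)}{|F_n|}.
\]
By (T1), $\rcp(D,\delta)$ may be computed in any subgroup containing $D$. Hence $\hT(\alpha)$, like $h_\alg(\lambda,\omega)$, is a supremum over countable invariant subgroups. {\em From now on we assume that $X$ is countable.}

We write $\vN$ for the von Neumann entropy. For its subadditivity and strong subadditivity, and for the inequalities of Holevo and Fano, see~\cite[Chapters 11 and 12]{NC}.

\section{Coherent sets}\label{s:coh}

The goal of this section is to show that trajectories contain large sets of the following kind.

\begin{definition}
A non-empty finite set $\Sigma\subseteq X$ is {\em $\eta$-coherent} if $|\omega-1|\le\eta$ on $\Sigma\times\Sigma$ and there is a state $\varphi$ of $A$ with $|\varphi(u_x)|\ge1-\eta$ for all $x\in\Sigma-\Sigma$.
\end{definition}

In \S\ref{ss:split} and \S\ref{ss:fg}, the letter $C$ denotes absolute constants, which may change from line to line.

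\subsection{Split lattices}\label{ss:split}

For a Euclidean lattice $\Lambda$, let $\cov(\Lambda)$ be its covolume in its own span, with $\cov(0)=1$, and let $Z(\Lambda)=\sum_{x\in\Lambda}e^{-\pi|x|^2}$. Quotients by primitive sublattices carry the quotient norm. By Poisson summation, translating a lattice within its span does not increase its Gaussian sum. Hence, for a primitive $\Lambda'\le\Lambda$,
\begin{equation}\label{e:Z}
Z(\Lambda)\le Z(\Lambda')Z(\Lambda/\Lambda').
\end{equation}
Comparison with an integral gives $Z(t\Z)\le1+1/t$ for $t>0$.

A {\em split lattice} of rank $2r$ is a Euclidean lattice with an even unimodular symmetric form $b$ of signature $(r,r)$, such that $b(x,y)=\langle Jx,y\rangle$ for an orthogonal involution $J$.

\begin{lemma}\label{l:null}
A split lattice $\Lambda$ of rank $2r>0$ contains a primitive vector $v$ with $b(v,v)=0$ and $|v|\le Cr^5$.
\end{lemma}
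\begin{proof}
It suffices to find a non-zero such vector. If some $v\ne0$ has $|v|^2<2$, then $b(v,v)=0$, because $b$ is even. Otherwise, since $\Lambda$ is isometric to its dual, its covering radius is at most $r$. Here we use the transference theorem~\cite{Ba}: the covering radius of a lattice of rank $n$, multiplied by the minimal length in its dual, is at most $n/2$.

Let $l=\min\{2r,5\}$. Choose orthonormal eigenvectors $a_1,\dots,a_l$ of $J$, with both eigenvalues represented, and $x_i\in\Lambda$ with $|x_i-100ra_i|\le r$. The entries of the matrix $(100r)^{-2}(b(x_i,x_j))$ differ from those of $(b(a_i,a_j))$ by less than $0.03$. So $(b(x_i,x_j))$ is a non-degenerate indefinite integer matrix with entries $O(r^2)$.

This form represents zero. For $l=5$ this is Meyer's theorem, and for $l=2r$ it holds because indefinite unimodular lattices represent zero~\cite[Chapters IV and V]{Se}. By Cassels' theorem~\cite[Chapter~6, \S8]{Ca}, an isotropic integral form in $l$ variables, whose coefficients have absolute values summing to $H$, has a non-trivial integer zero $(c_i)$ with $\max|c_i|\le(3H)^{(l-1)/2}$. Take $v=\sum c_ix_i$.
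\end{proof}

\begin{lemma}\label{l:lagr}
A split lattice $\Lambda$ of rank $2r$ contains a primitive sublattice $W$ of rank $r$ on which $b$ vanishes and such that
$\cov(W)\,Z(\Lambda)\le(r+2)^{Cr}$.
\end{lemma}
\begin{proof}
We use induction on $r$, the case $r=0$ being trivial. Take $v$ as in Lemma~\ref{l:null}, and put $v^\perp=\{x\in\Lambda:b(v,x)=0\}$ and $\Lambda'=v^\perp/\Z v$. The span of $\Lambda'$ is isometric to the Euclidean orthogonal complement of $\{v,Jv\}$, which is $J$-invariant. So $\Lambda'$ is split of rank $2r-2$. The lattice $\Lambda/v^\perp$ is dual to $\Z v$, and therefore \eqref{e:Z} gives
\[
Z(\Lambda)\le(1+1/|v|)\,Z(\Lambda')\,(1+|v|).
\]
Let $W'\le\Lambda'$ be given by induction, and let $W$ be its preimage in $v^\perp$. Then $\cov(W)=|v|\cov(W')$, so that $\cov(W)Z(\Lambda)\le(1+|v|)^2\cov(W')Z(\Lambda')$.
\end{proof}

\subsection{Coherent sets in finitely generated groups}\label{ss:fg}

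Let $Y\le X$ be finitely generated of rank $r$, and fix a Euclidean norm on $V=Y\otimes\R$. For $y\in Y$ we write $|y|$ for the norm of its image in $V$, and we put
\[
B=\{y\in Y:|y|\le1\},\qquad g(y)=e^{-\pi|y|^2},\qquad\Xi=\sum_{x,y\in Y}g(x)g(y)\omega(x,y).
\]

Suppose for a moment that $Y$ is torsion-free. Then $\omega(x,y)=\e((\Theta x)(y))$ for a skew-symmetric map $\Theta\colon V\to V^*$. With $Y^*\le V^*$ the dual lattice, let
\[
\Lambda=\{(y,\Theta y-k):y\in Y,\ k\in Y^*\}\le V\oplus V^*,\qquad b((y,\xi),(y',\xi'))=\xi(y')+\xi'(y).
\]
In the coordinates $(y,k)$ this form is $-k(y')-k'(y)$, so $\Lambda$ is a split lattice. Poisson summation in one of the two variables gives
\begin{equation}\label{e:poisson}
\Xi=Z(\Lambda)/\cov(Y).
\end{equation}

\begin{proposition}\label{p:coh}
For every finitely generated $Y\le X$, in the above notation:
\begin{enumerate}[\rm(1)]
\item $\|B\|_\omega^2\le e^{5\pi}\,\Xi$;
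\item for $0<\eps\le1$ there is a $7\eps^2$-coherent set $\Sigma\subseteq\{y\in Y:|y|\le\eps\}$ with $|\Sigma|\ge\eps^r(r+2)^{-Cr}\,\Xi^{1/2}$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) The function $g$ is summable and positive definite, so $\tilde g(z)=\sum_yg(y)\omega(z,y)$ is non-negative. Let $M$ be the matrix of $\omega$ on $B$. Since $g\ge e^{-\pi}$ on $B$, the positive semidefinite matrix $(\tilde g(x-x'))_{x,x'\in B}$ dominates $e^{-\pi}MM^*$. Its row sums, and hence its norm, are at most $\sum_{|z|\le2}\tilde g(z)\le e^{4\pi}\,\Xi$.

\smallskip
(2) We first remove the torsion. Let $L$ be a maximal isotropic subgroup of the torsion subgroup of $Y$, and let $Y'=\{y\in Y:\omega(y,L)=1\}$. Then $Y'$ has finite index in $Y$, and by maximality its torsion subgroup is $L$. So $\bar Y=Y'/L$ is a lattice in $V$, and $\omega$ descends to it. As $g$ is $L$-invariant, averaging each variable over $L$ removes from $\Xi$ all terms with $x\notin Y'$ or $y\notin Y'$. By \eqref{e:poisson},
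\begin{equation}\label{e:Xi}
\Xi=|L|^2Z(\Lambda)/\cov(\bar Y),
\end{equation}
where $\Lambda$ is now the split lattice of $\bar Y$.

Take $W\le\Lambda$ as in Lemma~\ref{l:lagr}. Let $Y_0\le\bar Y$ be its projection to the first coordinate, $V_0$ the span of $Y_0$, and $Y_1=\bar Y\cap V_0$. For $(v,\xi)$ and $(v',\xi')$ in the span of $W$ we have $\xi(v')=-\xi'(v)$. So $\beta(v,v')=\xi(v')$ is a well-defined alternating form on $V_0$. Counting dimensions, the span of $W$ is
\[
\{(v,\xi):v\in V_0,\ \xi|_{V_0}=\beta(v,\cdot)\}.
\]
Since $W$ is primitive, the kernel of $W\to Y_0$ is $(\bar Y/Y_1)^*$, whose covolume is $\cov(Y_1)/\cov(\bar Y)$. The quotient norm on $Y_0$ is $(|v|^2+|\beta v|^2)^{1/2}$. Therefore, with $\Delta=\det(1+\beta^*\beta)^{1/4}$,
\begin{equation}\label{e:covW}
\cov(W)\,\cov(\bar Y)=\Delta^2\,\cov(Y_0)\,\cov(Y_1).
\end{equation}

The bicharacter $\omega\,\e(-\beta)$ of $Y_1$ is trivial on $Y_0\times Y_1$, so it descends to the finite group $Y_1/Y_0$. By (T4) there is a group $Y_0\le Y_2\le Y_1$ on which $\omega=\e(\beta)$ and such that $\cov(Y_2)^2\le\cov(Y_0)\cov(Y_1)$. Give $V_0$ the new norm
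\[
|v|_0^2=\langle(1+\beta^*\beta)^{1/2}v,v\rangle\ge\max\{|v|^2,\langle|\beta|v,v\rangle\}.
\]
The covolume of $Y_2$ for this norm is $c=\Delta\,\cov(Y_2)$. By \eqref{e:covW}, Lemma~\ref{l:lagr} and \eqref{e:Xi},
\[
c^2\le\cov(W)\,\cov(\bar Y)\le(r+2)^{Cr}|L|^2/\,\Xi .
\]

A $|\cdot|_0$-ball of radius $\eps/2$ in $V_0$ has volume at least $\eps^r(r+2)^{-r}$ with respect to this norm. Averaging over its center, we find such a ball containing at least $\eps^r(r+2)^{-r}/c$ points of $Y_2$. Translate these points so that one of them is $0$, and let $\Sigma$ be their preimage in $Y'$. Then $\Sigma$ has the required cardinality, and $|x|\le|x|_0\le\eps$ for all $x\in\Sigma-\Sigma\supseteq\Sigma$.

It remains to check coherence. Since $|\beta(x,y)|\le|x|_0|y|_0$, we have $|\omega-1|\le2\pi\eps^2$ on $\Sigma\times\Sigma$. On the preimage $\widetilde Y_2$ of $Y_2$ in $Y'$, the cocycles $\sigma$ and $\e(\beta/2)$ have the same commutator. By (T2) and (T3), there is a state $\varphi$ of $C^*(\widetilde Y_2,\sigma)$ with
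\[
|\varphi(u_x)|=\exp\big(-\tfrac\pi2\langle|\beta|x,x\rangle\big)\ge1-\tfrac\pi2|x|_0^2 .
\]
By (T1), $\varphi$ extends to a state of $A$.
\end{proof}

\subsection{Coherent sets in trajectories}

\begin{lemma}\label{l:rel}
In case {\rm(a)} of the Twisted Bridge Theorem, let $E\in\FF(X)$ and let $Y_n$ be the group generated by $E_{F_n}$. Let $p_n\colon\R^{F_n\times E}\to Y_n\otimes\R$ send the basis vector $(s,e)$ to $\lambda_s(e)$. Then:
\begin{enumerate}[\rm(1)]
\item there is $E'\in\FF(X)$, independent of $n$, such that $T_{F_n}(E')$ contains every $y\in Y_n$ whose image in $Y_n\otimes\R$ lies in $p_n([-1,1]^{F_n\times E})$;
\item if $h_\alg(\lambda)<\infty$, then $Y_n$ has rank $O(n^{k-1})$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Identify $\Z^{F_{n+1}}$ with the group $R_n$ of polynomials in $\Z[t_1,\dots,t_k]$ of degree at most $n$ in each variable. Let $I_n\le R_n^E$ be the kernel of the surjection onto $Y_{n+1}$. The graded ring $\mathcal R=\bigoplus_nR_nz^n$ is generated by the elements $t^az$ with $a\in\{0,1\}^k$, so it is Noetherian. Hence the submodule $\bigoplus_nI_nz^n$ of $\mathcal R^E$ has finitely many homogeneous generators $v_jz^{n_j}$. Thus each $I_n$ is generated, as a group, by translates of the $v_j$ that lie in $I_n$.

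Put $c=\sum_j\|v_j\|_1$. Rounding the coefficients of these generators shows that every point of $I_n\otimes\R=\ker p_{n+1}$ is within $c$ of $I_n$ in the supremum norm. Now let $y$ be as in the statement. An integer vector representing $y$ differs from a point of the cube by an element of the kernel of $p_n$. So $y$ is also represented by an integer vector with entries bounded by $c+1$. We may therefore take $E'=E^{((c+1)|E|)}$.

\smallskip
(2) If some $e\in E$ were not annihilated by any non-zero polynomial, then $|T_F(E^{(m)})|\ge m^{|F|}$ for all $m$, and $h_\alg(\lambda)$ would be infinite. So each $e\in E$ is annihilated by some $f_e\ne0$. The translates of $f_e$ supported in $F_n$ are $n^k-O(n^{k-1})$ linearly independent relations among the $\lambda_s(e)$.
\end{proof}

\begin{proposition}\label{p:traj}
Assume {\rm(a)} or {\rm(b)}, and let $h_\alg(\lambda)<\infty$. For each $E\in\FF(X)$ there are $E'\in\FF(X)$, numbers $\eta_n\to0$ and $\eta_n$-coherent sets $\Sigma_n\subseteq T_{F_n}(E')$ such that
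\[
\log|\Sigma_n|\ge\log\|T_{F_n}(E)\|_\omega-o(|F_n|).
\]
\end{proposition}
\begin{proof}
In case (b), let $E'$ be the finite group generated by $E$. Apply Proposition~\ref{p:coh} to $Y=B=T_{F_n}(E')$, with $r=0$ and $\eps=1/n$.

In case (a), take $Y_n$, $p_n$ and $E'$ from Lemma~\ref{l:rel}, and put $\eps=(|F_n||E|)^{-1/2}$. Give $Y_n\otimes\R$ the quotient under $p_n$ of the norm $\eps\|\cdot\|_2$. Then $T_{F_n}(E)\subseteq B$, while every element of $Y_n$ of norm at most $\eps$ lies in $T_{F_n}(E')$. Now apply Proposition~\ref{p:coh}. The logarithm of the factor lost there is $O(n^{k-1}\log n)=o(|F_n|)$.
\end{proof}

\section{Approximating the topological side}\label{s:top}

In this section $G$, $(F_n)$ and the countable group $X$ are arbitrary. We show that a coherent set gives both a lower and an upper bound for $\rcp$.

\subsection{Almost invariant density operators}

Let $\Sigma$ be $\eta$-coherent, with $\eta\le1$, and let $(\pi,\HH,\xi)$ be the GNS representation of the corresponding state. Write $\pi_x=\pi(u_x)$, and let $[\zeta]$ denote the projection onto a unit vector $\zeta$. For a probability measure $\nu$ on $X$ with finite support $Q$, put
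\[
\rho=\rho(\nu)=\sum_y\nu(y)\,[\pi_y\xi].
\]

\begin{lemma}\label{l:rho}
In the above notation:
\begin{enumerate}[\rm(1)]
\item there is a non-zero projection $p$ of rank at most $|Q+\Sigma|/|\Sigma|$ with $\Tr(\rho p)\ge1-2\eta$;
\item $\vN(\rho)\le\log(2|Q+\Sigma|/|\Sigma|)+2\eta\log|Q|$;
\item if $\nu$ is $(D,\delta)$-invariant, then $1-\delta/2\le\Tr(\rho^{1/2}\pi_x\rho^{1/2}\pi_x^*)\le1$ for all $x\in D$;
\item $|\Tr(\rho\pi_x)|\le|\sum_y\nu(y)\omega(x,y)|$ for all $x\in X$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $Q'\subseteq Q$ be maximal such that the sets $y'+\Sigma$, $y'\in Q'$, are pairwise disjoint. Then $|Q'|\le|Q+\Sigma|/|\Sigma|$. Each $y\in Q$ lies in $y'+\Sigma-\Sigma$ for some $y'\in Q'$, and then $|\langle\pi_y\xi,\pi_{y'}\xi\rangle|\ge1-\eta$. Let $p$ project onto the span of the $\pi_{y'}\xi$.

(2) Both $\rho$ and $p$ are supported in the span of the $\pi_y\xi$ with $y\in Q$, which has dimension at most $|Q|$. Passing from $\rho$ to $p\rho p+(1-p)\rho(1-p)$ does not decrease the entropy, and the bound follows from (1).

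(3) We have $\|\pi_x\rho\pi_x^*-\rho\|_1\le\delta$. Apply the Powers--St\o rmer inequality $\|a^{1/2}-b^{1/2}\|_2^2\le\|a-b\|_1$.

(4) This follows from $\pi_y^*\pi_x\pi_y=\omega(x,y)\pi_x$.
\end{proof}

\subsection{The lower bound}

We regard each $x\in X$ as a function on $\widehat X$. The next lemma says that a quantum system from which each of the values $\chi(x)$, $x\in E_F$, can be read separately must have large entropy.

\begin{lemma}\label{l:rac}
Let $c<h_\alg(\lambda)$. There are $E\in\FF(X)$ and $\delta>0$ such that the following holds for all large $n$. If $J$ is a positive unital map from $C(\widehat X)$ to a matrix algebra, and $(\varphi_\chi)_{\chi\in\widehat X}$ is a continuous family of states of that algebra with
\[
|\varphi_\chi(J(x))-\chi(x)|\le2\delta\qquad\text{for all }\chi\in\widehat X,\ x\in E_{F_n},
\]
then $\vN(\int\varphi_\chi\,d\chi)\ge c|F_n|$.
\end{lemma}
\begin{proof}
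Choose a Borel partition $\{P_1,\dots,P_l\}$ of $\widehat X$ whose dynamical entropy $c'$ is greater than $c$. Choose $\eps\in(0,1/4)$ such that $\eps'=H(2\eps,1-2\eps)+2\eps\log l$ is less than $c'-c$. Convolving the indicator functions of the $P_i$ with a Fej\'er kernel, we get non-negative trigonometric polynomials $f_i$ with
\[
\sum_if_i=1\qquad\text{and}\qquad\sum_i\int_{P_i}f_i\,d\chi\ge1-\eps .
\]
Let $E$ contain all their frequencies, and let $\delta$ satisfy $2\delta\|\hat f_i\|_1\le\eps$ for all $i$.

Write $F=F_n$. For $s\in F$, let $i_s(\chi)$ be the index of the cell containing $\chi\circ\lambda_s$, and put $f_i^s(\chi)=f_i(\chi\circ\lambda_s)$. The frequencies of $f_i^s$ lie in $E_F$, so $|\varphi_\chi(J(f_i^s))-f_i^s(\chi)|\le\eps$.

Choose $\chi$ at random, record the classical variables $i_F=(i_s(\chi))_{s\in F}$, and prepare a quantum system $\mathsf Q$ in the state $\varphi_\chi$. The measurement $(J(f^s_i))_i$ on $\mathsf Q$ returns $i_s$ with probability at least $1-2\eps$. By the inequalities of Holevo and Fano, $\vN(i_s\,|\,\mathsf Q)\le\eps'$. Since $i_F$ is classical, strong subadditivity gives
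\[
H(i_F)\le\vN(i_F,\mathsf Q)\le\vN(\mathsf Q)+\sum_{s\in F}\vN(i_s\,|\,\mathsf Q)\le\vN(\mathsf Q)+\eps'|F| .
\]
Finally, $H(i_{F_n})/|F_n|\to c'$, and the state of $\mathsf Q$ is $\int\varphi_\chi\,d\chi$.
\end{proof}

Part (1) of the next proposition is the argument of Kerr and Li~\cite{KL}. We need it only when the entropy is infinite.

\begin{proposition}\label{p:low}
Let $c$, $E$ and $\delta$ be as in Lemma~\ref{l:rac}. For all large $n$:
\begin{enumerate}[\rm(1)]
\item $2\log\rcp(E_{F_n},\delta)\ge c|F_n|$;
\item $\log\rcp(E_{F_n},\delta)+\vN(\rho)\ge c|F_n|$ whenever $\rho=\rho(\nu)$ is as in Lemma~\ref{l:rho} and $\nu$ is $(E_{F_n},\delta)$-invariant.
\end{enumerate}
\end{proposition}
\begin{proof}
Put $N=\rcp(E_{F_n},\delta)$, and let $\Phi\colon A\to M_N(\C)$ and $\Psi\colon M_N(\C)\to A$ be corresponding ucp maps. Bars denote complex conjugate spaces and operators.

(1) The map $x\mapsto u_x\otimes\overline{u_x}$ is a unitary representation of $X$. So $J(x)=\Phi(u_x)\otimes\overline{\Phi(u_x)}$ defines a ucp map on $C(\widehat X)$. The formula
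\[
\varphi_\chi(a\otimes\bar b)=\tau\big(\gamma_\chi(\Psi(a))\,\Psi(b)^*\big)
\]
defines a state, because left and right multiplications on $L^2(A,\tau)$ commute. The hypothesis of Lemma~\ref{l:rac} holds, and a state of $M_N(\C)\otimes\overline{M_N(\C)}$ has entropy at most $2\log N$.

(2) Let $q$ be the projection onto the finite-dimensional range of $\rho$. As before, $J(x)=\Phi(u_x)\otimes\overline{q\pi_xq}$ defines a ucp map on $C(\widehat X)$, now with values in $M_N(\C)\otimes\mathcal B(\overline{q\HH})$. View $\zeta=\rho^{1/2}$ as a unit vector of $\HH\otimes\overline{q\HH}$, and define states by
\[
\varphi_\chi(a\otimes\bar b)=\big\langle(\pi\gamma_\chi\Psi(a)\otimes\bar b)\zeta,\zeta\big\rangle .
\]
For $x\in E_{F_n}$, the number $\varphi_\chi(J(x))$ is within $\delta$ of $\chi(x)\Tr(\rho^{1/2}\pi_x\rho^{1/2}\pi_x^*)$. By Lemma~\ref{l:rho}(3), it is within $2\delta$ of $\chi(x)$. Every $\varphi_\chi$ has second marginal $\bar\rho$, so $\vN(\int\varphi_\chi\,d\chi)\le\log N+\vN(\rho)$ by subadditivity. Now apply Lemma~\ref{l:rac}.
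\end{proof}

\subsection{The upper bound}

We use the matrix Bernstein inequality~\cite[Theorem~1.6]{Tr} in the following form. Let $Z_1,\dots,Z_l$ be independent copies of a random $N\times N$ matrix $Z$ such that $\|Z\|$, $\|\mathbb EZ^*Z\|$ and $\|\mathbb EZZ^*\|$ are all at most $\Gamma$. Then, for $0<\delta\le1$,
\begin{equation}\label{e:bern}
\mathbb P\Big(\Big\|\frac1l\sum_iZ_i-\mathbb EZ\Big\|\ge\delta\Big)\le2N\exp\Big(-\frac{l\delta^2}{4\Gamma}\Big).
\end{equation}
The next lemma allows us to apply it in $A$.

\begin{lemma}\label{l:comp}
Let $D,P\subseteq X$ be finite, and suppose that every element of $P$ is a sum of at most $t$ elements of $D$. There is a projection $q$ on $\ell^2(X)$ of rank at most $(2t|P|)^{|D|}$ such that $\|a\|\le2\|qaq\|$ for all $a=\sum_{x\in P}a_xu_x$.
\end{lemma}
\begin{proof}
Let $f^2$, with $f\ge0$, be the distribution of $\sum_{x\in D}n_xx$, where the $n_x$ are independent and uniform in $\{1,\dots,2t|P|\}$. For $x\in P$, the number $k(x)=\sum_zf(x+z)f(z)$ lies between $1-1/(2|P|)$ and $1$. Let $q$ be the coordinate projection onto the support of $f$. The ucp map
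\[
b\mapsto\sum_{y,z}f(y)f(z)\langle b\delta_z,\delta_y\rangle\,u_yu_z^*
\]
sends $qaq$ to $\sum_xk(x)a_xu_x$. This element is within $\|a\|/2$ of $a$, because $|a_x|\le\|a\|$.
\end{proof}

\begin{proposition}\label{p:up}
Let $E\in\FF(X)$, let $0<\delta\le1/12$, and let $m$ be as in Lemma~\ref{l:peters}. There is a constant $C=C(E,\delta)$ such that, for every non-empty finite $F\subseteq G$ and every $\delta^2$-coherent set $\Sigma$,
\[
\rcp(E_F,24\delta)\le C|F|^2e^{\delta|F|}\cdot\frac{|P+\Sigma|}{|T_F(E)|}\cdot\frac{\|P\|_\omega^2}{|\Sigma|},\qquad\text{where }P=T_F(E^{(2m)}).
\]
\end{proposition}
\begin{proof}
Let $\nu=\nu_F$. The measure $\nu*\nu$ is $(E_F,\delta)$-invariant and has support $P$. Put $\rho=\rho(\nu*\nu)$, and take $p$ from Lemma~\ref{l:rho}(1). The function
\[
k(x)=\sum_y\sqrt{\nu(y)\nu(y+x)}
\]
is supported in $P$, is at most $1$, and is at least $1-\delta/2$ on $E_F$. Define $\phi\colon A\to\mathcal B(p\HH)$ and $\psi\colon\mathcal B(\HH)\to A$ by
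\[
\phi(a)=p\pi(a)p,\qquad\psi(b)=\sum_{x\in P}k(x)\,\Tr(\rho^{1/2}b\rho^{1/2}\pi_x^*)\,u_x .
\]
The map $\phi$ is ucp. With $\zeta_y=\sqrt{\nu(y)}\,\rho^{1/2}\pi_y^*$ we have $\psi(b)=\sum_{y,z}\Tr(\zeta_y^*b\zeta_z)\,u_y^*u_z$, so $\psi$ is completely positive. Moreover $\tau(\psi(1))=1$. By Lemmas~\ref{l:rho}(4) and~\ref{l:peters}, the number $\Gamma=\|\psi(1)\|\ge1$ satisfies
\begin{equation}\label{e:Gamma}
\Gamma\le\sum_{x\in P}\Big|\sum_y\omega(x,y)\nu(y)\Big|^2\le\|P\|_\omega^2\,\|\nu\|_2^2\le\frac{e^{\delta|F|}\,\|P\|^2_\omega}{|T_F(E)|}.
\end{equation}

Fix $x\in E_F$. For a random $\chi\in\widehat X$, consider $Z=\gamma_\chi^{-1}\psi\phi\gamma_\chi(u_x)$. Averaging over $\chi$ retains only the coefficient of $u_x$, so
\[
\mathbb EZ=c_xu_x,\qquad c_x=k(x)\,\Tr(\rho^{1/2}p\pi_xp\rho^{1/2}\pi_x^*).
\]
Since $\|(1-p)\rho^{1/2}\|_2\le\sqrt2\,\delta$, Lemma~\ref{l:rho}(3) gives $|c_x-1|\le\delta+2\sqrt2\,\delta\le4\delta$.

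The Schwarz inequality $\psi(b)^*\psi(b)\le\Gamma\psi(b^*b)$ shows that $Z^*Z$ and $ZZ^*$ are both at most $\Gamma\gamma_\chi^{-1}(\psi(1))$. The mean of this element is $\Gamma\cdot1$. So $\|Z\|$, $\|\mathbb EZ^*Z\|$ and $\|\mathbb EZZ^*\|$ are at most $\Gamma$. The same bounds hold for $qZq$, where $q$ is given by Lemma~\ref{l:comp} with $D=E_F$ and $t=2m|F|$. The logarithm of the rank of $q$ is $O(|F|^2)$.

By \eqref{e:bern}, a union bound over $x\in E_F$, and Lemma~\ref{l:comp}, there are $l\le C|F|^2\Gamma$ characters $\chi_1,\dots,\chi_l$ with
\[
\Big\|\frac1l\sum_i\gamma_{\chi_i}^{-1}\psi\phi\gamma_{\chi_i}(u_x)-u_x\Big\|\le2\delta+4\delta\qquad\text{for all }x\in E_F.
\]
This average is $\Psi_0\Phi(u_x)$, for the following maps into and out of $\mathcal B(p\HH)^{\oplus l}$:
\[
\Phi(a)=(\phi\gamma_{\chi_i}(a))_i,\qquad\Psi_0((b_i)_i)=\frac1l\sum_i\gamma_{\chi_i}^{-1}\psi(b_i).
\]
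Since $0\in E_F$, the element $a_0=\Psi_0(1)$ is within $6\delta$ of $1$. So $\Psi=a_0^{-1/2}\Psi_0(\cdot)a_0^{-1/2}$ is ucp and $\|\Psi-\Psi_0\|\le18\delta$. Thus $\rcp(E_F,24\delta)\le l\,|P+\Sigma|/|\Sigma|$, and \eqref{e:Gamma} concludes the proof.
\end{proof}

\section{Proof of the Twisted Bridge Theorem}\label{s:proof}

\begin{proof}[\bf Proof of the Twisted Bridge Theorem]
Put $h=h_\alg(\lambda)$. If $h=\infty$, then $\hT(\alpha)=\infty$ by Proposition~\ref{p:low}(1), and $h_\alg(\lambda,\omega)=\infty$ by Lemma~\ref{l:norm}(1). So assume that $h<\infty$. For each fixed $E''\in\FF(X)$ we then have
\begin{equation}\label{e:h}
\log|T_{F_n}(E'')|\le(h+o(1))|F_n| .
\end{equation}

We first prove that $\hT(\alpha)\ge h_\alg(\lambda,\omega)$. Fix $E_0\in\FF(X)$, and let $\Sigma_n\subseteq T_{F_n}(E')$ and $\eta_n$ be given by Proposition~\ref{p:traj} for $E_0$. Fix $c<h$, take $E$ and $\delta$ from Lemma~\ref{l:rac}, and then take $m$ and $\nu_{F_n}$ from Lemma~\ref{l:peters}. Let $\rho_n$ be the density operator built from $\Sigma_n$ and $\nu_{F_n}$. The sum of $\Sigma_n$ and the support of $\nu_{F_n}$ lies in $T_{F_n}(E'+E^{(m)})$. As $\eta_n\to0$, Lemma~\ref{l:rho}(2) and \eqref{e:h} give
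\[
\vN(\rho_n)\le(h+o(1))|F_n|-\log|\Sigma_n| .
\]
Therefore, by Proposition~\ref{p:low}(2),
\[
\log\rcp(E_{F_n},\delta)\ge\log\|T_{F_n}(E_0)\|_\omega-(h-c+o(1))|F_n| .
\]
Divide by $|F_n|$ and take the limit superior. Then let $c\to h$ and take the supremum over $E_0$.

\smallskip
For the converse inequality, fix $E_0\in\FF(X)$ and $\delta_0>0$. Let $0<\delta\le\min\{1/12,\delta_0/24\}$, and choose $E\supseteq E_0$ in $\FF(X)$ such that $\log|T_{F_n}(E)|\ge(h-\delta)|F_n|$ for all large $n$. Take $m$ from Lemma~\ref{l:peters} and put $P_n=T_{F_n}(E^{(2m)})$. Let $\Sigma_n$ be given by Proposition~\ref{p:traj} for $E^{(2m)}$. For large $n$ the set $\Sigma_n$ is $\delta^2$-coherent, and $|P_n+\Sigma_n|$ is bounded by \eqref{e:h}. So Proposition~\ref{p:up} yields
\[
\log\rcp((E_0)_{F_n},\delta_0)\le\log\rcp(E_{F_n},24\delta)\le\log\|P_n\|_\omega+(2\delta+o(1))|F_n| .
\]
As $\delta$ is arbitrarily small, $\hT(\alpha)\le h_\alg(\lambda,\omega)$.

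\smallskip
In the last assertion of the theorem, one inequality follows from Lemma~\ref{l:norm}(2) and (3), and the other from Proposition~\ref{p:traj}.
\end{proof}

Hypotheses (a) and (b) were used only in Proposition~\ref{p:traj}.

\begin{question}
For which amenable groups and which F\o lner sequences does $\hT(\alpha)=h_\alg(\lambda,\omega)$ hold for all $X$?
\end{question}

\section{Applications to noncommutative tori}\label{s:tori}

\subsection{Proof of the Twisted Yuzvinski Formula}

We write $\asymp$ for equality up to bounded factors. We use a standard covering argument. In a fixed dimension $d$, if $K$ is a symmetric convex body and $t\ge1$, then $tK$ is covered by $O(t^d)$ translates of $\frac12K$. Hence, for any lattice $\Lambda$, the set $\Lambda\cap tK$ is covered by $O(t^d)$ lattice translates of $\Lambda\cap K$. In particular, bounded dilations change lattice point counts by bounded factors, and $Z(\Lambda)$ is comparable to the number of points of $\Lambda$ in the unit ball.

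\begin{proof}[\bf Proof of the Twisted Yuzvinski Formula]
(1) By John's theorem, there is a Euclidean norm on $\R^d$ whose unit ball $K_n'$ satisfies $K'_n\subseteq K_n\subseteq\sqrt d\,K_n'$. Put $B_n=K_n'\cap\Z^d$, and let $\Xi_n$ and $\Lambda_n$ be the objects of \S\ref{ss:fg} for this norm.

Lemma~\ref{l:rel}(1), applied to $\{0,\pm e_1,\dots,\pm e_d\}$, gives a fixed $E'$ with $B_n\subseteq T_{F_n}(E')$. Conversely, for every $E\in\FF(\Z^d)$, the set $T_{F_n}(E)$ lies in a dilate of $K_n'$ by a factor $O(n)$. So it is covered by $O(n^d)$ translates of $B_n$. By the classical formula $h_\alg(S)=h(S)$, the Twisted Bridge Theorem and Lemma~\ref{l:norm}(2),
\[
h(S)=\lim_n\frac{\log|B_n|}n,\qquad\hT(\alpha_{S,\Theta})=\limsup_n\frac{\log\|B_n\|_\omega}n .
\]
Proposition~\ref{p:coh} with $\eps=1/4$, together with Lemma~\ref{l:norm}, gives $\|B_n\|^2_\omega\asymp\Xi_n$. By \eqref{e:poisson},
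\[
\Xi_n\asymp\mathrm{vol}(K_n)\,Z(\Lambda_n)\asymp\mathrm{vol}(K_n)\,N_n .
\]
Finally, $\mathrm{vol}(K_n)\asymp|B_n|$, because $K_n$ contains a fixed neighborhood of $0$.

\smallskip
(2) Put $R=\kappa^{n/2}$ and $j=\lfloor n/2\rfloor$. The body $S^{-j}K_n$ is spanned by vectors of length $O(R)$. Among them, $S^{-j}e_1$ and $S^{n-j-1}e_1$ have length $\asymp R$, and their directions approach the two eigenlines of $S$. So $S^{-j}K_n$ lies between two fixed dilates of $[-R,R]^2$. Since $S$ preserves the real form $\theta\det$, a change of variables gives
\begin{equation}\label{e:Nn}
N_n\asymp\nu_\theta(R)^2,\qquad\text{where }\ \nu_\theta(R)=|\{(q,p)\in\Z^2:|q|\le R,\ |q\theta-p|\le1/R\}| .
\end{equation}
By (1),
\[
\hT(\alpha_{S,\theta})=\frac{1+\gamma(\theta)}2\log\kappa,\qquad\text{where }\ \gamma(\theta)=\limsup_{R\to\infty}\frac{\log\nu_\theta(R)}{\log R}\in[0,1].
\]

The function $\nu_\theta(R)$ counts the points in $[-1,1]^2$ of a planar lattice of covolume $1$. Hence $\nu_\theta(R)\asymp1/\ell_\theta(R)$, where
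\[
\ell_\theta(R)=\min_{(q,p)\ne(0,0)}\max\{|q|/R,\ R|q\theta-p|\}\le1
\]
is the minimal length in that lattice.

Let $0<\gamma<1$. Suppose that $\ell_\theta(R)\le R^{-\gamma}$ for arbitrarily large $R$. Since $\theta$ is irrational, we obtain infinitely many fractions $p/q$ with
\[
|q\theta-p|\le|q|^{-(1+\gamma)/(1-\gamma)},
\]
so $\mu(\theta)\ge2/(1-\gamma)$. Conversely, if $\mu(\theta)>2/(1-\gamma)$, then there are infinitely many such fractions, and $\ell_\theta(R)\le R^{-\gamma}$ for $R=|q|^{1/(1-\gamma)}$. Therefore $\gamma(\theta)=1-2/\mu(\theta)$, as required.
\end{proof}

\subsection{Failure of the addition formula}

From now on we fix $S\in\mathrm{SL}_2(\Z)$ with spectral radius $\kappa>1$.

\begin{corollary}
There are irrational numbers $\theta_1,\theta_2$ such that $\hT(\alpha_{S,\theta_i})=\log\kappa$ for $i=1,2$, while $\hT(\alpha_{S,\theta_1}\otimes\alpha_{S,\theta_2})=\frac32\log\kappa$.
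\end{corollary}
\begin{proof}
We build the two continued fractions in alternating stages, writing $q_j$ for the denominators of the convergents of the number being extended. At each stage, append partial quotients equal to $1$ until the last denominator $q_j$ exceeds all denominators produced at earlier stages, for both numbers. Then append one partial quotient so large that $q_{j+1}\ge q_j^j$, and call the interval $[q_j,q_{j+1})$ {\em exceptional} for this number. Both numbers are Liouville, which gives the first assertion. All exceptional intervals are pairwise disjoint.

Suppose that $R$ lies in a non-exceptional interval $[q_j,q_{j+1})$ of $\theta_i$, so that $q_{j+1}\le2R$. By the best approximation property, every $(q,p)\neq(0,0)$ with $|q|\le R$ satisfies $|q\theta_i-p|\ge1/(2q_{j+1})\ge1/(4R)$. So $\ell_{\theta_i}(R)\ge1/4$.

Hence, for every large $R$, one of the two numbers $\nu_{\theta_i}(R)$ is $O(1)$ and the other is $O(R)$. As $\gamma(\theta_1)=1$, we get
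\[
\limsup_{R\to\infty}\frac{\log(\nu_{\theta_1}(R)\,\nu_{\theta_2}(R))}{\log R}=1 .
\]
The tensor product lies over $S\oplus S$. As in \eqref{e:Nn}, it has $N_n\asymp\nu_{\theta_1}(R)^2\nu_{\theta_2}(R)^2$ with $R=\kappa^{n/2}$. By part (1) of the Twisted Yuzvinski Formula, its entropy is $\log\kappa+\frac12\log\kappa$.
\end{proof}

\subsection{The entropy of the trace}

We need three facts about $h_\tau$; see~\cite{CNT,NS,Vo}. The first two are $h_\tau(\alpha)\le\hT(\alpha)$ and $h_\tau(\alpha^l)\le l\,h_\tau(\alpha)$ for $l\ge1$.

The third comes directly from the definition. Recall that $h_\tau(\alpha)$ is the supremum of $\lim_n\frac1nH_\tau(\psi,\alpha\psi,\dots,\alpha^{n-1}\psi)$ over all ucp maps $\psi$ from finite-dimensional algebras to $A$, and that $H_\tau$ is a supremum over decompositions of $\tau$. Let $\psi_1,\dots,\psi_n\colon\C^R\to A$ be ucp. Let $(a_{i_1\dots i_n})$ be finitely many positive elements with sum $1$, such that $\tau(a_{i_1\dots i_n})$ is a product distribution. Let $a_i^{(j)}$ be the sum of those with $i_j=i$. The decomposition $\tau=\sum\tau(a_{i_1\dots i_n}\,\cdot\,)$ then gives
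\begin{equation}\label{e:cnt}
H_\tau(\psi_1,\dots,\psi_n)\ge I_1+\dots+I_n,
\end{equation}
where $I_j$ is the mutual information of the joint distribution $(i,i')\mapsto\tau(a_i^{(j)}\psi_j(\delta_{i'}))$.

\begin{corollary}
If $\theta\in\Q(\kappa)$ is irrational, then $h_\tau(\alpha_{S,\theta})=\hT(\alpha_{S,\theta})=\frac12\log\kappa$.
\end{corollary}
\begin{proof}
Write $\alpha=\alpha_{S,\theta}$. Quadratic irrationals have $\mu(\theta)=2$, so $h_\tau(\alpha)\le\hT(\alpha)=\frac12\log\kappa$. In the rest of the proof, implied constants do not depend on $l$ or $n$.

For a non-zero $x\in\Z^2$ there is $c\in\Q(\kappa)$ with $\theta\det(x,S^jx)=c(\kappa^j-\kappa^{-j})$ for all even $j$. After replacing $x$ by a multiple, $c$ is an algebraic integer. Then the field trace of $c\kappa^j$ is an integer, so $\theta\det(x,S^jx)\in\Z+O(\kappa^{-j})$ for even $j>0$.

Fix a large even $l$. Put $R=\lfloor\kappa^{l/2}\rfloor$ and $U_j=\alpha^{jl}(u_x)$ for $1\le j\le n$. Then $U_jU_{j'}=\e(-\beta_{jj'})U_{j'}U_j$ for a real skew-symmetric matrix with $\beta_{jj'}=O(\kappa^{-l|j-j'|})$. In particular $\|\beta\|=O(R^{-2})$. With $w$ and $\Omega$ as in (T3), the unitaries $V_j=U_j\otimes w(e_j)$ commute.

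Consider the Fej\'er partition of unity on the circle,
\[
f_i(z)=\frac1R\sum_{|m|<R}\Big(1-\frac{|m|}R\Big)\e(-mi/R)\,z^m,\qquad i\in\Z/R\Z .
\]
Writing $\varphi_\Omega$ for the vector state of $\Omega$, put
\[
\psi_j(\delta_i)=f_i(U_j),\qquad a_{i_1\dots i_n}=(\id\otimes\varphi_\Omega)\big(f_{i_1}(V_1)\cdots f_{i_n}(V_n)\big).
\]
These elements are positive and have sum $1$. A relation $\sum_jm_jS^{jl}x=0$ with $|m_j|<R$ implies $\sum_jm_j\kappa^{jl}=0$, and hence that all $m_j$ vanish. So $\tau(a_{i_1\dots i_n})=R^{-n}$, and \eqref{e:cnt} applies.

By (T3), $a_i^{(j)}=\mathbb E\,f_i(\e(g)U_j)$, where $g$ is a centered Gaussian variable of variance $O(R^{-2})$. So the pair $(i,i')$ defining $I_j$ can be sampled as follows. Choose $z$ uniformly on the circle, independently of $g$. Then choose $i$ and $i'$ independently, with probabilities $f_i(\e(g)z)$ and $f_{i'}(z)$.

Measuring distances modulo $R$, we have $f_i(\e(t))=O((1+|Rt-i|)^{-2})$. Hence $\mathbb E\log(2+|i-i'|)=O(1)$, which implies $H(i'-i)=O(1)$. Since $i'$ is uniform,
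\[
I_j\ge\log R-H(i'-i)\ge\log R-O(1).
\]
It follows that $l\,h_\tau(\alpha)\ge h_\tau(\alpha^l)\ge\frac l2\log\kappa-O(1)$. Now let $l\to\infty$.
\end{proof}

\begin{question}
Is there a formula for $h_\tau(\alpha_{S,\theta})$ that holds for every $\theta$?
\end{question}

\end{document}
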